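\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Symp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{N}
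\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\st}{st}
\newcommand{\abcd}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\sabcd}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Denominators of Fourier expansions at cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the denominators of the Fourier coefficients of modular forms at arbitrary cusps. For elliptic modular forms we describe, up to scaling, all possible systems of $p$-adic valuations at the cusps. We deduce an effective $q$-expansion principle, valid at the primes dividing the level, for Siegel, Hilbert, Hermitian, orthogonal and exceptional modular forms. In the Siegel case it is optimal at every cusp up to a power of the logarithm of the level. We also determine the exact denominator of a newform on $\Gamma_0(N)$ at every cusp. The main tools are a Jensen formula on $\PP^1(\Q_p)$ and restriction to modular curves.
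\end{abstract}

\maketitle

\section{Introduction}

This article is about the denominators that appear when a modular form $f$ with integral Fourier coefficients is expanded at another cusp. Brunault and Neururer \cite{BN} bounded the coefficient field of $f|g$ for $g=\sabcd ABCD\in\SL_2(\Z)$, and determined it for newforms on $\Gamma_0(N)$. They ended by asking for effective bounds on the denominators. We obtain such bounds for modular forms on tube domains of any dimension, and we determine the denominator exactly for newforms on $\Gamma_0(N)$. Our bounds are expressed using the algebraic integers
\[
M^*=M\prod_{p\mid M}p^{1/(p-1)}\qquad(M\geq1).
\]

We begin with elliptic modular forms. In Theorem \ref{thm:jensen} we show that the $p$-adic valuation of a form of weight $k$, as a function of the cusp, is the potential of a positive measure of mass $k$, and that up to scaling there is no other constraint. It follows that for $f$ of level $N$ the denominator of $f|g$ divides $(M^*)^k$ with $M=N/\gcd(C,N)$, and this is best possible (Theorem \ref{thm:elliptic}). At the worst cusps this constant is known. It was found by Deligne and Rapoport \cite[VII.3.20]{DR} for $\Gamma_0(p)$, by Zywina \cite[Theorem 3.3]{Zy} for the cusp $0$ of $\Gamma_1(N)$, and by Kling \cite{Kl} for $\Gamma(N)$, following a method of Conrad \cite{Co}. What matters for us is that Theorem \ref{thm:jensen} gives inequalities in which the level does not appear at all (Proposition \ref{prop:harnack}).

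This allows us to pass to higher dimension in Section \ref{sec:tube}. Any given Fourier coefficient of a modular form on a tube domain can be read off from its restriction to a suitable modular curve. We have no control on the level of that curve, and we need none. The resulting Theorem \ref{thm:tube} applies to vector-valued forms and to all primes. Its proof uses no integral model of a higher-dimensional Shimura variety, and it covers the exceptional domain.

In Section \ref{sec:siegel} we refine the bound for Hilbert--Siegel modular forms. For a Siegel modular form of degree $d$, weight $k$ and level $N$ with integral coefficients, Theorem \ref{thm:siegel} says that
\[
(M_1^*\cdots M_d^*)^k\cdot f|g \quad\text{has integral coefficients,}\qquad M_i=N/\gcd(c_i,N),
\]
where $c_1,\dots,c_d$ are the elementary divisors of the lower left block of $g\in\Symp_{2d}(\Z)$. The factor $(M_1\cdots M_d)^k$ is needed for every $g$, and the remaining factor is $O_{d,k}((\log 2N)^{dk})$. In dimension greater than one, we know of no earlier explicit bound at the primes dividing the level that applies to all forms.

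The last section concerns a newform $f$ of weight $k$ on $\Gamma_0(N)$. We prove in Theorem \ref{thm:newform} that its denominator at a cusp of width $w$ is exactly $w^{k/2}$, times an explicit factor dividing $\sqrt p$ for each prime with $p^2\,\|\,N$ and $p\,\|\,C$. The best previous result is that of \v{C}esnavi\v{c}ius, Neururer and Saha \cite[Theorem 1.3]{CNS}, which was the key to their work on the Manin constant; see also \cite{Ed}, and \cite{Da} for non-trivial Nebentypus. Their general lower bound for the valuation of $f|g$ is
\[
-\tfrac k2v_p(w)+1-\tfrac12v_p\bigl(\gcd(\delta,N/\delta)\bigr)\qquad(\delta=\gcd(C,N)),
\]
with modifications for small exponents and for $p=2$. We show that the unbounded loss in the last term never occurs, and we prove the matching upper bound wherever there is a denominator.

\subsection*{Notations}
The weight $k$ action on functions on the upper half-plane $\h$ is written $f|g$, as in \cite{BN}, and $q^y=e^{2\pi iy\tau}$. We put $T^x=\sabcd1x01$ and $R^x=\sabcd10x1$.

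We fix a prime $p$ and an isomorphism $\C\cong\overline{\Q}_p$. This gives a valuation $v$ on $\C$ with $v(p)=1$. A complex number is an algebraic integer if and only if its valuation is non-negative for all such choices. For a Fourier series $f$, we let $v(f)$ be the infimum of the valuations of its coefficients (of their coordinates, if they are vectors). We put $\eps=1/(p-1)$, so that $v(M^*)$ is $v(M)+\eps$ if $p\mid M$, and $0$ otherwise.

\section{Valuations and eta quotients}

\subsection{Definitions}
The space $M_k(\Gamma(N))$ has a basis of forms with integer coefficients. Hence for a nonzero weakly holomorphic form $f$ on $\Gamma(N)$, the infimum $v(f)$ is attained, and $v(fh)=v(f)+v(h)$. We need the following classical form of the $q$-expansion principle.

\begin{theorem}\cite{DR,KM}\label{thm:KM}
Let $f$ be a weakly holomorphic modular form on $\Gamma(N)$, and let $n\geq v(N)$. Then $v(f|g)=v(f)$ for every $g\in\Gamma_0(p^n)$.
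\end{theorem}

Indeed, the valuation at a cusp is the order of $f$ along the component of the special fibre of $X(N)$ through that cusp \cite[VII.3.10]{DR}. These components are indexed by $\PP^1(\Z/p^{v(N)}\Z)$, see \cite[12.6.2, 13.7.6]{KM}.

For $n\geq1$ let $\PP_n=\PP^1(\Z/p^n\Z)$ and $\infty=(1:0)$. If $n\geq v(N)$, Theorem \ref{thm:KM} applied to the translates of $f$ shows that there is a function $v_f:\PP_n\to\Q$ such that
\[
v_f(g\infty)=v(f|g)\qquad(g\in\SL_2(\Z)).
\]
For $x,y\in\PP_n$ we define $\langle x,y\rangle=n+\eps$ if $x=y$. Otherwise we let $\langle x,y\rangle$ be the largest $j\geq 0$ such that $x\equiv y\bmod p^j$. This pairing is invariant under $\SL_2(\Z)$.

\subsection{An extremal eta quotient}
Let $\Delta=\eta^{24}$ and
\[
U_N(\tau)=\prod_{d\mid N}\Delta(N\tau/d)^{\mu(d)N/d}.
\]
This function has no zero in $\h$. It has integer coefficients and leading coefficient $1$.

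\begin{lemma}\label{lem:eta}
The function $U_N$ is a holomorphic modular form of weight $12\varphi(N)$ on $\Gamma_0(N)$. Let $g=\sabcd ABCD\in\SL_2(\Z)$ and $M=N/\gcd(C,N)$. Then $U_N|g$ vanishes at infinity if and only if $N\mid C$, and
\[
v(U_N|g)=-12\varphi(N)\,v(M^*).
\]
\end{lemma}

\begin{proof}
For $m\geq1$ and $c=\gcd(C,m)$, there is an integer $b$ such that
\begin{equation}\label{eq:delta}
\Delta(m\tau)|g=(m/c)^{-12}\Delta\Bigl(\frac{c\tau+b}{m/c}\Bigr).
\end{equation}
This series has order $c^2/m$ in $q$. So the order of $U_N|g$ is
\[
\sum_{d\mid N}\mu(d)\gcd(C,N/d)^2=\prod_{\ell^a\|N}\bigl(\gcd(C,\ell^a)^2-\gcd(C,\ell^{a-1})^2\bigr).
\]
It is non-negative, and positive exactly when $N\mid C$.

If $p\nmid M$, all factors of $U_N|g$ have valuation $0$. Suppose $p\mid M$. The factors with $p\nmid d$ have valuation $-12v(M)$ and total exponent $(1+\eps)\varphi(N)$. Those with $p\,\|\,d$ have valuation $-12(v(M)-1)$ and total exponent $-\eps\varphi(N)$. Adding up gives the formula.
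\end{proof}

\section{The valuations of a modular form at the cusps}

In this section we determine which functions on $\PP_n$ are of the form $v_f$. We fix $N$ with $v(N)=n\geq1$. This is no restriction, since the level may be increased.

\begin{lemma}\label{lem:vanishing}
Let $h$ be a weakly holomorphic form of weight $0$ on $\Gamma(N)$ with $v_h\geq0$. If $h|g$ vanishes at infinity for every $g\in\Gamma_0(p^n)$, then $v(h)>0$.
\end{lemma}

\begin{proof}
We use the trace in the manner of Serre \cite[\S3]{Se}. By Theorem \ref{thm:KM} we may replace $h$ by the product of its translates under $\Gamma(N)\backslash\Gamma_0(p^n)$. Then $h$ is invariant under $\Gamma_0(p^n)$, and $h=O(q)$.

The form $Z=\Delta(\tau)^{p^n}/\Delta(p^n\tau)\in1+q\Z[[q]]$ has weight $12(p^n-1)$. By \eqref{eq:delta} we have $v(Z|g)>0$ for $g\notin\Gamma_0(p^n)$. The sum
\[
\sum_{g\in\Gamma_0(p^n)\backslash\SL_2(\Z)}(h^{p^n}Z)|g
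\]
is weakly holomorphic of level one and has $v$-integral coefficients. It is therefore equal to $\Delta^{p^n-1}Q(j)$ for a polynomial $Q$ with $v$-integral coefficients. Modulo the maximal ideal of $v$, such a series is either zero or of order at most $p^n-1$. But the sum is congruent to $h^{p^n}Z=O(q^{p^n})$. Hence $h^{p^n}Z$ reduces to zero.
\end{proof}

The following theorem is an analogue of Jensen's formula.

\begin{theorem}\label{thm:jensen}
Let $f\in M_k(\Gamma(N))$ be nonzero. There are unique rational numbers $c$ and $(m_x)_{x\in\PP_n}$ such that
\begin{equation}\label{eq:jensen}
v_f(y)=c+\sum_{x\in\PP_n}m_x\langle x,y\rangle\quad(y\in\PP_n),\qquad\sum_{x\in\PP_n}m_x=k.
\end{equation}
They satisfy $m_x\geq0$ for all $x$. Conversely, every family of rational numbers $(c,(m_x))$ with $m_x\geq0$ has a positive multiple which arises in this way from a modular form on $\Gamma(p^n)$.
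\end{theorem}

\begin{proof}
The matrix $(\langle x,y\rangle)$ is the sum of $\eps$ times the identity and of the matrices of the equivalence relations $x\equiv y\bmod p^j$ for $1\leq j\leq n$. So it is positive definite, and its row sums are constant. This gives existence and uniqueness.

Let $k_0=12\varphi(p^n)$. For each $x$ choose $g_x\in\SL_2(\Z)$ with $g_x\infty=x$, and put $Y_x=p^{k_0(n+\eps)}U_{p^n}|g_x^{-1}$. By Lemma \ref{lem:eta} we have $v_{Y_x}(y)=k_0\langle x,y\rangle$, and $Y_x|g$ vanishes at infinity if and only if $g\infty=x$. For a common denominator $r\geq 1$ of $c$ and the $m_x$, let
\[
Y=p^{rk_0c}\prod_xY_x^{rm_x}.
\]
If all $m_x$ are non-negative, this form proves the converse.

Now let $c$ and $m_x$ be attached to $f$. Then $h=f^{rk_0}/Y$ is weakly holomorphic of weight $0$, and $v_h=0$. If $m_x<0$ for some $x$, then $h|g$ vanishes at infinity whenever $g\infty=x$. Lemma \ref{lem:vanishing} then gives $v(h|g_x)>0$, a contradiction.
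\end{proof}

The inequalities $m_x\geq0$ take the place of the intersection theory used in \cite{DR,Co,Kl}.

\begin{corollary}
Let $\Gamma(N)\subset\Gamma\subset\SL_2(\Z)$. As $f$ runs through the nonzero modular forms on $\Gamma$ of all weights $k\geq1$, the functions $(v_f-v(f))/k$ are exactly the rational points of a simplex. Its vertices correspond to the orbits of $\Gamma$ on $\PP_n$.
\end{corollary}

\begin{proof}
By uniqueness, the probability measure $(m_x/k)$ is $\Gamma$-invariant. Conversely, an invariant rational probability measure is realised by the product of the translates of $Y$ under $\Gamma(N)\backslash\Gamma$.
\end{proof}

\section{Bounding the denominator of $f|g$}

In the next proposition the level of $f$ is arbitrary.

\begin{proposition}\label{prop:harnack}
Let $f$ be a modular form of weight $k$ on a congruence subgroup. Let $g=\sabcd ABCD\in\SL_2(\Z)$, let $j=v(C)$, and let $r>j$ be an integer. Suppose that $v(f|R^t)\geq a$ for all $t\in p^r\Z$.
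\begin{enumerate}
\item We have $v(f|g)\geq a-k(r-j+\eps)$.
\item If moreover $v(f|R^t)\geq a-b$ for all $t\in\Z$, then
\[
v(f|g)\geq a-\frac{r-j+\eps}{r+\eps}\,(b+k\eps).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $f\neq0$ and that \eqref{eq:jensen} holds with $n>r$. For $i\in\{0,r\}$ let $X_i=\{(1:t):t\in p^i\Z\}\subset\PP_n$, and let $K_i(x)$ be the mean of $\langle x,y\rangle$ over $y\in X_i$. If $x\in X_i$, then
\[
K_i(x)=i+p^{-1}+\dots+p^{i-n}+\eps p^{i-n}=i+\eps.
\]
For $x\notin X_0$ we have $K_0(x)=0$, and for $x\notin X_r$ we have $K_r(x)=\langle x,\infty\rangle<r$. Put $\lambda=j/(r+\eps)$. Since $\langle g\infty,\infty\rangle=j$, every $x$ satisfies
\[
\langle x,g\infty\rangle\geq\min(j,\langle x,\infty\rangle)=\min(j,K_r(x))\geq\lambda K_r(x).
\]
Let $S=\sum m_xK_r(x)$. As the $m_x$ are non-negative, we get $v(f|g)\geq c+\lambda S$ and $S\leq k(r+\eps)$. Averaging \eqref{eq:jensen} over $X_r$ gives $c+S\geq a$. Hence $v(f|g)\geq a-(1-\lambda)k(r+\eps)$, which is (1).

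In case (2), averaging over $X_0$ gives $c+k\eps\geq a-b$. The result follows on writing $c+\lambda S=\lambda(c+S)+(1-\lambda)c$.
\end{proof}

\begin{theorem}\label{thm:elliptic}
Let $f$ be a modular form of weight $k$ on a congruence subgroup.
\begin{enumerate}
\item Suppose $f\in M_k(\Gamma(N))$. Let $g=\sabcd ABCD\in\SL_2(\Z)$ and $M=N/\gcd(C,N)$. Then $v(f|g)\geq v(f)-k\,v(M^*)$. For $f=U_N$, equality holds for all $g$ and all $v$.
\item If $f|R^M=f$ for some $M\geq1$, then $v(f|R)\geq v(f)-k\,v(M^*)$.
\end{enumerate}
\end{theorem}

\begin{proof}
In (1), the case $p\nmid M$ is Theorem \ref{thm:KM}. If $p\mid M$, the same theorem shows that Proposition \ref{prop:harnack}(1) applies with $r=v(N)$ and $a=v(f)$. The equality is Lemma \ref{lem:eta}.

In (2), the number $v(f|R^t)$ depends only on $t$ modulo a power of $p$, and it equals $v(f)$ for $t\in M\Z$. So it equals $v(f)$ for all $t\in p^{v(M)}\Z$. This settles the case $p\nmid M$. Otherwise we apply Proposition \ref{prop:harnack}(1) with $r=v(M)$ and $j=0$.
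\end{proof}

\section{Modular forms on tube domains}\label{sec:tube}

\subsection{Definitions}
General references are \cite{FK,Sa}. Let $V$ be a finite-dimensional Jordan algebra over $\Q$ such that $V_\R$ is Euclidean. Let $\Omega\subset V_\R$ be its open cone, which is self-dual for $\tr(xy)$, and let $\mathcal D=V_\R+i\Omega$. Let $G$ be the simply connected $\Q$-group attached to the Kantor--Koecher--Tits Lie algebra of $V$. The group $G(\R)$ acts on $\mathcal D$. There are opposite parabolic subgroups $P=LU$ and $L\overline U$, and isomorphisms $u:V\to U$ and $\bar u:V\to\overline U$, such that
\[
u(b)z=z+b,\qquad\bar u(s)z=(z^{-1}+s)^{-1}.
\]
The basic example is $V=\Sym_d(\Q)$ and $G=\Symp_{2d}$, where $u(b)=\sabcd1b01$ and $\bar u(s)=\sabcd10s1$.

Every invertible $s\in V$ belongs to an $\mathfrak{sl}_2$-triple with $s^{-1}$ and the grading element. This gives a homomorphism $\iota_s:\SL_2\to G$ over $\Q$ with
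\[
\iota_s(T^t)=u(ts^{-1}),\qquad\iota_s(R^t)=\bar u(ts),\qquad\iota_s\sabcd{t^{-1}}00t=\nu(t),
\]
where $\nu$ is a central cocharacter of $L$ which does not depend on $s$. In the example, $\iota_s\sabcd abcd=\sabcd a{bs^{-1}}{cs}d$.

The automorphy factor $J(g,z)\in L(\C)$ is defined by $g\,u(z)\in u(gz)J(g,z)\overline U(\C)$. We fix an algebraic matrix representation $\rho$ of $L(\C)$ such that $\rho(\nu(t))=t^\kappa$ with $\kappa\geq0$, and put
\[
(f|g)(z)=\rho(J(g,z))^{-1}f(gz).
\]
A modular form is a holomorphic function $f$ on $\mathcal D$, invariant under a congruence subgroup of $G(\Q)$, such that each $f|g$ with $g\in G(\Q)$ has an expansion $\sum_\beta a(\beta)e^{2\pi i\tr(\beta z)}$. Here $\beta$ runs through the points of a lattice of $V$ lying in $\overline\Omega$.

For Hilbert modular forms of weight $(k_\sigma)$ we have $\kappa=\sum k_\sigma$. In scalar weight $k$ we have $\kappa=dk$ for Siegel and Hermitian forms of degree $d$, while $\kappa=2k$ for orthogonal groups and $\kappa=3k$ for the exceptional domain.

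\subsection{Restriction to modular curves}
For a modular form $f$ and $s\in V\cap\Omega$ we put
\[
f_s(\tau)=f(\tau s^{-1})\qquad(\tau\in\h).
\]
Such restrictions were used by Poor and Yuen \cite{PY} to study the vanishing of Siegel modular forms. A different way of passing to elliptic modular forms while keeping the valuation appears in \cite{BD}.

\begin{lemma}\label{lem:restrict}
The coordinates of $f_s$ are modular forms of weight $\kappa$ on a congruence subgroup of $\SL_2(\Z)$. For $t\in\Z$ we have $f_s|R^t=(f|\bar u(ts))_s$ and $v(f_s|R^t)\geq v(f|\bar u(ts))$.
\end{lemma}

\begin{proof}
Let $\gamma=\sabcd abcd\in\SL_2(\Q)$. Applying $\iota_s$ to the triangular decomposition of $\gamma T^\tau$, we find $\iota_s(\gamma)(\tau s^{-1})=(\gamma\tau)s^{-1}$ and $J(\iota_s(\gamma),\tau s^{-1})=\nu(c\tau+d)$. Hence $f_s|\gamma=(f|\iota_s(\gamma))_s$. The inverse image of a congruence subgroup under $\iota_s$ contains a congruence subgroup. Finally, the restriction of $\sum a(\beta)e^{2\pi i\tr(\beta z)}$ is $\sum a(\beta)q^{\tr(\beta s^{-1})}$. The exponents are non-negative and each occurs finitely often. This gives holomorphy at the cusps and the inequality.
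\end{proof}

\begin{lemma}\label{lem:separate}
Let $a(\beta_0)$ be a Fourier coefficient of a modular form $h$. Every coset $s_0+\Lambda$ of a lattice in $V$ contains an element $s\in\Omega$ such that $a(\beta_0)$ is a Fourier coefficient of $h_s$.
\end{lemma}

\begin{proof}
Choose $y_0\in\Omega$ outside the countably many hyperplanes $\tr(\beta y)=0$ with $\beta\in V\setminus\{0\}$. On a compact neighbourhood of $y_0$ in $\Omega$ we have $\tr(\beta y)\gg\|\beta\|$ for $\beta\in\overline\Omega$. So only finitely many indices $\beta$ of $h$ satisfy $\tr(\beta y)=\tr(\beta_0y)$ somewhere on this neighbourhood. On a smaller one, only $\beta_0$ does. By homogeneity the same holds on an open cone $\Omega_0\subset\Omega$. The open cone $\Omega_0^{-1}$ contains arbitrarily large balls, so it contains some $s\in s_0+\Lambda$. Then $a(\beta_0)$ is the coefficient of $q^{\tr(\beta_0s^{-1})}$ in $h_s$.
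\end{proof}

\subsection{The effective $q$-expansion principle}

\begin{theorem}\label{thm:tube}
Let $f$ be a modular form on $\mathcal D$ which is invariant under $\bar u(\Lambda)$ for a lattice $\Lambda\subset V$. Let $s\in V$ and $M\geq1$ be such that $Ms\in\Lambda$. Then
\[
v(f|\bar u(s))\geq v(f)-\kappa\,v(M^*).
\]
In particular, if the coefficients of $f$ are algebraic integers, then so are those of $(M^*)^\kappa f|\bar u(s)$.
\end{theorem}

\begin{proof}
The form $h=f|\bar u(s)$ and the hypothesis on $M$ depend only on $s+\Lambda$. Let $a(\beta_0)$ be a coefficient of $h$. By Lemma \ref{lem:separate} we may assume that $s\in\Omega$ and that $a(\beta_0)$ is a coefficient of $h_s=f_s|R$. By Lemma \ref{lem:restrict} we have $f_s|R^M=f_s$ and $v(f_s)\geq v(f)$. We apply Theorem \ref{thm:elliptic}(2) to each coordinate of $f_s$, and get $v(a(\beta_0))\geq v(f)-\kappa\,v(M^*)$.
\end{proof}

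This covers every zero-dimensional cusp. Indeed $\overline UP$ is open in $G$, so any $g\in G(\Q)$ can be written as $u(b)\bar u(s)g'$ with $f|u(b)=f$ and $g'\in P(\Q)$. The element $g'$ permutes the indices, and multiplies the coefficients by roots of unity and by the constant matrix $\rho(J(g',z))^{-1}$. When the group has good reduction, the result takes the following form.

\begin{corollary}\label{cor:tube}
Fix a model of $G$ over $\Z$, and let $\Gamma(N)$ be the kernel of $G(\Z)\to G(\Z/N\Z)$. Suppose that over $\Z_{(p)}$ the model is reductive and $\nu$ extends to it, and that $\rho(L(\Z_{(p)}))$ consists of $v$-integral matrices. Then for every modular form $f$ on $\Gamma(N)$ and every $g\in G(\Z)$,
\[
v(f|g)\geq v(f)-\kappa\,v(N^*).
\]
\end{corollary}

\begin{proof}
Over a semilocal ring we have $G=U\overline UP$ on points \cite[XXVI, 5.2]{SGA}. Write $g=u(b)\bar u(s)g'$ accordingly over $\Z_{(p)}$. The outer factors preserve $v$. The form $f|u(b)$ is invariant under $\Gamma(NN')$ for some $N'$ prime to $p$. Since $\overline U$ is a vector group over $\Z_{(p)}$, we have $\bar u(NN''s)\in\Gamma(NN')$ for some $N''$ prime to $p$. We conclude by Theorem \ref{thm:tube} with $M=NN''$.
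\end{proof}

For example, the hypotheses hold at every prime for Baily's group of type $E_7$ \cite{Ba,Gr} in scalar weight $k$. So if a form of level $N$ on the exceptional domain has integral coefficients, its denominators at all cusps divide $(N^*)^{3k}$.

\section{Optimising the bound for Siegel and Hilbert modular forms}\label{sec:siegel}

Theorem \ref{thm:tube} sees only the order of $s$ modulo $\Lambda$. We now use part (2) of Proposition \ref{prop:harnack} to separate the contributions of the elementary divisors of $s$.

Let $F$ be a totally real field with ring of integers $\OO$, and let $V=\Sym_d(F)$, so that $G(\Q)=\Symp_{2d}(F)$. We take the automorphy factor $\prod_\sigma\det(\sigma(C)z_\sigma+\sigma(D))^{k_\sigma}$ with $k_\sigma\geq0$, where $\sigma$ runs through the embeddings of $F$. For a prime $\fp\mid p$, let $k_\fp$ be the sum of the $k_\sigma$ for which $v\circ\sigma$ induces $\fp$.

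\begin{theorem}\label{thm:siegel}
Let $f$ be a modular form of weight $(k_\sigma)$ on $\Gamma(\fn)$, where $\fn$ is a nonzero ideal of $\OO$, and let $g=\sabcd ABCD\in\Symp_{2d}(\OO)$. Write the $p$-primary part of the module $C\cdot(\OO/\fn)^d$ as $\bigoplus_i\OO/\fp_i^{e_i}$, and let $M_i$ be the characteristic of the ring $\OO/\fp_i^{e_i}$. Then
\[
v(f|g)\geq v(f)-\sum_ik_{\fp_i}\,v(M_i^*).
\]
\end{theorem}

\begin{proof}
Let $\OO'=\OO\otimes\Z_{(p)}$, a semilocal principal ideal domain. Let $\mathcal M$ be the space of forms invariant under $\Gamma(N'\fn)$ for some $N'$ prime to $p$. It is stable under $\Symp_{2d}(\OO')$. We prove the inequality for all $f\in\mathcal M$ and $g\in\Symp_{2d}(\OO')$. We may assume that $v(f)$ is finite.

\emph{Step 1.} As in Corollary \ref{cor:tube}, write $g=u(b)\bar u(s)g'$ over $\OO'$, with $g'$ block upper-triangular. The outer factors preserve $\mathcal M$ and $v$, and $C\in s\,\GL_d(\OO')$. So it suffices to treat $g=\bar u(s)$ with $s\in\Sym_d(\OO')$. Theorem \ref{thm:tube} already gives a constant $c_0$ such that
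\begin{equation}\label{eq:crude}
v(f|g)\geq v(f)-c_0\qquad(f\in\mathcal M,\ g\in\Symp_{2d}(\OO')).
\end{equation}
Applied to $\pm s$, it also shows that $\bar u(s)$ preserves $v$ on $\mathcal M$ when $s\equiv0\bmod\fn\OO'$. Thus for $s\in\Sym_d(\OO')$, the number $v(f|\bar u(s))$ depends only on $s$ modulo $\fn\OO'$.

\emph{Step 2.} Let $s\in\Sym_d(F)$. The graph of $s$ meets $\OO'^{2d}$ in a Lagrangian direct summand. A basis of it forms the first $d$ columns of a matrix $\gamma=\sabcd{X}*{sX}*\in\Symp_{2d}(\OO')$, where $X\OO'^d=\{x\in\OO'^d:sx\in\OO'^d\}$. Then $\bar u(s)=\gamma\sabcd{X^{-1}}*0{{}^tX}$, so that
\begin{equation}\label{eq:iwasawa}
v(f|\bar u(s))=v(f|\gamma)-\sum_\sigma k_\sigma v(\sigma(\det X)),\qquad\OO'^d/X\OO'^d\cong(s\OO'^d+\OO'^d)/\OO'^d.
\end{equation}

\emph{Step 3.} Let $s_0\in\Sym_d(\OO\otimes\Z_p)$ have rank $r$ at $\fp$ and be zero at the other primes above $p$. Congruences in this step are taken in $\OO\otimes\Z_p$. Suppose that $p^js_0\equiv0\bmod\fn$ with $j\geq1$. We claim that
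\begin{equation}\label{eq:block}
v(f|\bar u(s_1))\geq v(f)-rk_\fp(j+\eps)\qquad(s_1\in\Sym_d(\OO),\ s_1\equiv s_0\bmod\fn).
\end{equation}
Let $m\geq1$. By Step 1 we may assume $s_1\equiv s_0\bmod p^m\fn$, without changing the left-hand side. Let $a(\beta_0)$ be a coefficient of $h=f|\bar u(s_1)$. By Lemma \ref{lem:separate} there is a totally positive definite $s\in s_1+\Sym_d(p^mN'\fn)$ such that $a(\beta_0)$ is a coefficient of $h_s$. Note that $h=f|\bar u(s)$.

Consider the elliptic modular form $f'=f_{s/p^m}$. By Lemma \ref{lem:restrict} we have $(f'|R^{p^m})(\tau)=h_s(p^m\tau)$ and
\[
v(f'|R^t)\geq v(f|\bar u(ts/p^m))\qquad(t\in\Z).
\]
If $p^{m+j}\mid t$, the right-hand side equals $v(f)$. For any $t\in\Z$, the module attached to $ts/p^m$ in \eqref{eq:iwasawa} is isomorphic to $ts_0\cdot(\OO/p^m)^d$, which is a quotient of $(\OO_\fp/p^m)^r$. By \eqref{eq:crude} and \eqref{eq:iwasawa}, the right-hand side is therefore at least $v(f)-c_0-rmk_\fp$. Proposition \ref{prop:harnack}(2) now gives
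\[
v(a(\beta_0))\geq v(f'|R^{p^m})\geq v(f)-\frac{j+\eps}{m+j+\eps}\,(c_0+rmk_\fp+\kappa\eps).
\]
This bound does not depend on $\beta_0$, so it holds for $v(h)$. Letting $m$ tend to infinity proves \eqref{eq:block}.

\emph{Step 4.} Let $s\in\Sym_d(\OO')$. Over each $\OO_\fp$, the bilinear form $s$ has a Jordan splitting: it is an orthogonal sum of scalar multiples of unimodular forms. This writes $s$ as a sum of matrices $s_0$ of the kind considered in Step 3, and of matrices divisible by $\fn$. A block of rank $r$ which is nonzero modulo $\fn$ accounts for $r$ of the summands $\OO/\fp_i^{e_i}$. These have the same characteristic $p^j$, and $p^js_0\equiv0\bmod\fn$. Since $\bar u$ is a homomorphism, we may apply \eqref{eq:block} to one block after another. This gives the theorem.
\end{proof}

For $F=\Q$ this is the statement given in the introduction.

\begin{remark}
Let $F=\Q$, and let $\vartheta$ be a form of level one and weight $k$ with integer coefficients and constant term $1$, such as a power of the theta series of $E_8$. Put $f(z)=\vartheta(Nz)$. Then $(f|\bar u(s))(z)=(\vartheta|\bar u(s/N))(Nz)$, and $\Symp_{2d}(\Z_{(p)})$ preserves $v(\vartheta)$. In Step 1 only the class of $b$ modulo $p$ matters, so we may take $b$ integral. Then \eqref{eq:iwasawa} gives
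\[
v(f|g)=-k\,v\bigl(\#\,C\cdot(\Z/N\Z)^d\bigr)\qquad(g\in\Symp_{2d}(\Z)).
\]
So at every cusp the bound is optimal up to a factor dividing $\prod_{p\mid N}p^{dk/(p-1)}$. By Mertens' estimate, this product is $O_{d,k}((\log 2N)^{dk})$.
\end{remark}

\section{Determining the exact denominator}

Throughout this section $f=\sum a_rq^r$ is a newform of weight $k$ on $\Gamma_0(N)$, and $n=v(N)$. Let $\pi$ be the local component of $f$ at $p$, a representation of $\GL_2(\Q_p)$ with trivial central character. Let $\omega$ denote the Teichm\"uller character of a finite field of characteristic $p$. If $n=2$, there are two possibilities, and we define $\st(f)\in[0,\frac12]$ as follows.
\begin{itemize}
\item If $\pi$ is the generic constituent of the representation induced from $(\chi,\chi^{-1})$, we may assume $\chi=\omega^i$ on $\Z_p^\times$ with $0<i\leq(p-1)/2$. We put $\st(f)=i/(p-1)$.
\item Otherwise $\pi$ is supercuspidal, attached to a character $\theta$ of the unramified quadratic extension. We may assume $\theta=\omega^{(p-1)i}$ on the units, with $0<i<(p+1)/2$. We put $\st(f)=(i-1)/(p-1)$.
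\end{itemize}

\begin{theorem}\label{thm:newform}
Let $g=\sabcd ABCD\in\SL_2(\Z)$, let $w=N/\gcd(C^2,N)$ be the width of the cusp $g\infty$, and let $l=\min(v(C),n)$.
\begin{enumerate}
\item If $n\neq2l$ or $n=0$, then $v(f|g)=-\frac k2v(w)$.
\item If $n=2l\geq4$, then $v(f|g)\geq0$.
\item If $n=2l=2$, then $v(f|g)=-\st(f)$.
\end{enumerate}
Hence the denominator ideal of $f|g$ has valuation $\st(f)$ in case (3), and $\frac k2v(w)$ in all other cases.
\end{theorem}

For example, the newform of weight $2$ and level $49$ is supercuspidal at $7$ with $i=2$. Its denominator at the cusp $1/7$ is $1-\zeta_7$.

\subsection{The Kirillov model}
We realise $\pi$ on functions on $\Q_p^\times$, with $(\pi\sabcd ab01\xi)(y)=\psi(by)\xi(ay)$. Here $\psi$ is the $p$-component of the standard character of the ad\`eles, and has kernel $\Z_p$. The newvector $\xi_0$ is supported on $\Z_p$, and $\xi_0(y)=p^{-tk/2}a_{p^t}$ when $v(y)=t\geq0$. For $n\geq2$ it is the indicator function of $\Z_p^\times$. Put $\xi_c=\pi(R^c)\xi_0$. If $c$ is an integer divisible by $N/p^n$, the factorisation of the global Whittaker function gives (compare \cite[\S3]{CS})
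\begin{equation}\label{eq:whittaker}
f|R^{-c}=\sum_{t\in\Z}\ \sum_{r\geq1,\ p\nmid r}a_r\,p^{tk/2}\,\xi_c(p^tr)\,q^{p^tr}.
\end{equation}

The case $n=0$ of Theorem \ref{thm:newform} follows from Theorem \ref{thm:KM}. In general, replacing $g$ by $Tg$ if necessary, we may assume $p\nmid A$. Theorem \ref{thm:KM} then gives $v(f|g)=v(f|R^{-c})$ for an integer $c$ as above with $v(c)=l$. It remains to study $\xi_c$.

\subsection{The case $n\neq2l$}
Since the $a_r$ are integral and $a_1=1$, Theorem \ref{thm:newform}(1) follows from \eqref{eq:whittaker} and the next proposition. Its proof cuts $\xi_0$ into eigenvectors of a compact group, an idea taken from the microlocal lifts and minimal vectors of \cite{Ne,HNS}. Explicit formulas for $\xi_c$, obtained case by case, are given by Assing \cite{As}. The argument below is uniform in $\pi$ and $p$.

\begin{proposition}\label{prop:generic}
Let $c\in\Z_p$ with $v(c)=l\neq n/2$, and let $e=\max(0,n-2l)$. Then $\xi_c(y)=\zeta(y)\xi_0(p^ey)$, where each $\zeta(y)$ is a root of unity.
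\end{proposition}

\begin{proof}
This is clear if $l\geq n$. Suppose $n/2<l<n$, and let $r=\lceil(n-l)/2\rceil$, so that $n-l\leq2r\leq l$. Consider the group
\[
H=\Bigl\{h=\abcd ab{b'}d:\ a,d\in1+p^r\Z_p,\ b\in p^{-r}\Z_p,\ b'\in p^{l+r}\Z_p\Bigr\}.
\]
It is normalised by $R^c$, because $2r\leq l$ and
\begin{equation}\label{eq:conj}
R^{-c}hR^c=\abcd{a+bc}b{b'+(d-a)c-bc^2}{d-bc}.
\end{equation}
Since $l+2r\geq n$, the map $h\mapsto(b\bmod\Z_p,\ b'\bmod p^n)$ is a homomorphism. Its kernel $H_0$ fixes $\xi_0$, and $H$ acts on $\pi^{H_0}$ through an abelian group.

For $u\in\Z_p^\times$, let $\phi_u$ be the indicator function of $u+p^r\Z_p$. It is the mean of $\psi(-ux)\pi(T^x)\xi_0$ over $x\in p^{-r}\Z_p$, so it lies in $\pi^{H_0}$. The elements of $\pi^{H_0}$ are functions invariant under $1+p^r\Z_p$. Hence $\phi_u$ spans the subspace of $\pi^{H_0}$ on which these $T^x$ act by $\psi(ux)$, and so $\phi_u$ is an eigenvector of $H$. The character of $\phi_1$ is $\psi(b+\beta b')$ for some $\beta\in p^{-n}\Z_p$. Conjugating by $\sabcd u001$, we see that the character of $\phi_u$ is $\psi(ub+\beta b'/u)$.

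Put $u'=u-\beta c^2/u$. As $\beta c^2\in p\Z_p$, the map $u\mapsto u'$ permutes $(\Z/p^r\Z)^\times$. By \eqref{eq:conj}, the elements $T^x$ and $\sabcd{1+z}001$ of $H$ act on $\pi(R^c)\phi_u$ by $\psi(u'x)$ and $\psi(-\beta cz/u)$ respectively. This determines the function up to a scalar:
\[
\pi(R^c)\phi_u=\lambda_u\,\pi(T^{x_u})\phi_{u'},\qquad x_u=-\beta c/(uu')\in p^{l-n}\Z_p.
\]
Thus $\lambda_u$ is an eigenvalue of $\sabcd{u'/u}001T^{-x_u}R^c$. This matrix lies in the compact group $\sabcd{\Z_p^\times}{p^{l-n}\Z_p}{p^l\Z_p}{\Z_p^\times}$, and $\pi$ is smooth, so $\lambda_u$ is a root of unity. Summing over $u$ modulo $p^r$ proves the proposition in this case.

Finally suppose $l<n/2$. The Atkin--Lehner matrix $W=\sabcd01{-p^n}0$ acts on $\xi_0$ by a sign, and $R^cW=c\sabcd{p^n/c^2}{1/c}01R^{-p^n/c}$. Hence
\[
\xi_c(y)=\pm\psi(y/c)\,\xi_{-p^n/c}(p^ny/c^2).
\]
Since $v(p^n/c)>n/2$, the previous cases apply.
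\end{proof}

\subsection{The case $n=2l$}
We use two results of \cite{CNS} for $p=2$. First, if $n=2l\in\{4,6\}$, then $v(f|g)\geq k/2$ \cite[Theorem 1.3]{CNS}. So we may exclude these cases. Second, a non-dihedral supercuspidal representation of $\GL_2(\Q_2)$ with trivial central character has conductor exponent at most $7$ \cite[\S3]{CNS}.

We may therefore assume that $\pi$ is attached to a character $\theta$ of $E^\times$, for a quadratic \'etale algebra $E$ over $\Q_p$. If $\pi$ is not supercuspidal, then $E=\Q_p^2$ and $\theta=(\chi,\chi^{-1})$. If $n=2$, we take $E$ split or unramified as above. Let $\OO_E$ be the maximal order, $\fP$ its radical and $\mathfrak d$ its different. Let $\fP^b$ be the conductor of $\theta$. The conductor formula reads
\begin{equation}\label{eq:conductor}
\fP^b\mathfrak d=p^l\OO_E.
\end{equation}
The exponent of $\mathfrak d$ is at most $1$ for odd $p$, and at most $3$ for $p=2$. So $b\geq2$ in the remaining cases of (2), while $b=1$ in (3).

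We recall the construction of $\pi$ from the Weil representation \cite[\S\S1, 3, 4]{JL}. For $\Phi\in C_c^\infty(E^\times)$, the function
\[
K_\Phi(y)=|y|^{1/2}\int_{\Nm z=y}\theta(z)\Phi(z)\,dz
\]
lies in the Kirillov model. We normalise the measure so that the units of norm one have volume $1$. We have $\pi(R^c)K_\Phi=\gamma K_{\Phi'}$, where $\gamma$ is a root of unity and
\[
\Phi'(z)=|c|^{-1}\int_E\Phi(x)\,\psi(\Nm(x-z)/c)\,dx .
\]
Here $dx$ is the self-dual measure, so that $\vol(\OO_E)^{-2}=\#(\OO_E/\mathfrak d)$.

Let $\Phi$ be equal to $\theta^{-1}$ on $\OO_E^\times$ and to zero elsewhere. Then $K_\Phi$ is the indicator function of $\Nm\OO_E^\times$, and $\Phi'$ is
\[
I_c(z)=p^l\int_{\OO_E^\times}\theta^{-1}(x)\,\psi(\Nm(x-z)/c)\,dx .
\]
Only $y\in\Z_p$ occur in \eqref{eq:whittaker}, since the width is prime to $p$. For such $y$ we have
\begin{equation}\label{eq:weil}
(\pi(R^c)K_\Phi)(y)=\gamma\,|y|^{1/2}\sum_z\theta(z)I_c(z),
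\end{equation}
where $z$ runs through the elements of $\OO_E$ of norm $y$, modulo the units of norm one. Indeed $\theta I_c$ is invariant under these units. In the split case $I_c$ vanishes outside $\OO_E$, because one of the two integrations then pairs a character of conductor $p^l$ with an additive character of larger conductor.

If $E$ is split or unramified, then $\xi_0=K_\Phi$. If $E$ is ramified, then $\xi_0(y)=K_\Phi(y)+K_\Phi(uy)$ for a unit $u$ which is not a norm. In that case $\xi_c(y)$ is the sum of the expressions \eqref{eq:weil} for $(c,y)$ and $(uc,uy)$.

\begin{lemma}\label{lem:slope}
If $z\in\OO_E$ has norm $y$ and $v(y)=t$, then $v\bigl(p^{tk/2}|y|^{1/2}\theta(z)\bigr)\geq0$.
\end{lemma}

\begin{proof}
We have $p^{tk/2}|y|^{1/2}=p^{t(k-1)/2}$. If $E$ is a field, then $\theta^2$ is trivial on $\Q_p^\times$, so $\theta$ has finite order. If $E$ is split, we must show that $p^{(k-1)/2}\chi(p)^{\pm1}$ is integral. For a twist of the Steinberg representation, $v(\chi(p))=\pm\frac12$ and $k\geq2$. For a principal series, twist $f$ by the Dirichlet character of $p$-power conductor which makes $\chi^{\pm1}$ unramified. The number in question becomes a reciprocal root of an Euler factor of a newform, so it is an algebraic integer.
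\end{proof}

In view of \eqref{eq:whittaker}, \eqref{eq:weil} and Lemma \ref{lem:slope}, the next lemma proves Theorem \ref{thm:newform}(2).

\begin{lemma}
If $b\geq2$, then $v(I_c(z))\geq0$ for all $z$.
\end{lemma}

\begin{proof}
Let $r=\lfloor b/2\rfloor$, so that $3r\geq b$. On a coset $x=x_0(1+h)$ with $h\in\fP^r$, the integrand is a root of unity times
\[
Q(h)=\theta^{-1}(1+h)\,\psi\bigl((\Nm(x_0+x_0h-z)-\Nm(x_0-z))/c\bigr).
\]
It suffices to show that $S=\int_{\fP^r}Q(h)\,dh$ has valuation at least $-l$. Since $(1+h)(1+h')\equiv(1+h+h')(1+hh')\bmod\fP^b$, we have
\[
Q(h+h')=Q(h)Q(h')\mathcal B(h,h'),\qquad\mathcal B(h,h')=\theta(1+hh')\,\psi\bigl(\Nm(x_0)\tr(h\overline{h'})/c\bigr).
\]
The function $\mathcal B$ is a bicharacter of $\fP^r$. By \eqref{eq:conductor}, its radical $\mathcal R$ contains $\fP^{b-r}$. Expanding the square gives $|S|^2=\vol(\fP^r)\int_{\mathcal R}Q$, and $Q$ is a character on $\mathcal R$. So $|S|^2$ is an integer multiple of $\vol(\fP^r)\vol(\fP^{b-r})=p^{-2l}$.

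The values of $Q$ are roots of unity of $p$-power order, so $S^2\in\Q(\mu_{p^\infty})$. This field has a single prime above $p$. Hence $v(S)=v(\overline S)=\frac12v(|S|^2)\geq-l$.
\end{proof}

For $n=2$ the coefficient of $q$ in \eqref{eq:whittaker} is $\gamma I_c(1)$. So the following lemma proves Theorem \ref{thm:newform}(3), and completes the proof of the theorem. Like the corresponding estimates in \cite{CNS}, it rests on Stickelberger's theorem.

\begin{lemma}
If $n=2$, then $v(I_c(z))\geq-\st(f)$ for all $z\in\OO_E$, with equality for $z\in\OO_E^\times$.
\end{lemma}

\begin{proof}
Let $\psi_0(t)=\psi(t/c)$, a non-trivial character of $\mathbb F_p$. We expand $\psi_0(\Nm x)$ in the characters $\mu$ of $\mathbb F_p^\times$, and obtain
\[
I_c(z)=\frac{\psi_0(\Nm z)}{p(p-1)}\sum_\mu\mathcal G(\mu^{-1})\,\mathcal G_z(\mu),\qquad
\mathcal G_z(\mu)=\sum_{x\in(\OO_E/p)^\times}\theta^{-1}(x)\mu(\Nm x)\psi_0(-\tr(x\bar z)),
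\]
where $\mathcal G$ is the Gauss sum over $\mathbb F_p$. If $z$ is a unit, $\mathcal G_z(\mu)$ is a Gauss sum over $\mathbb F_{p^2}$ or a product of two Gauss sums over $\mathbb F_p$. Replacing the additive character in a Gauss sum by the trivial one either makes it zero or leaves its valuation unchanged. So $v(\mathcal G_z(\mu))\geq v(\mathcal G_1(\mu))$ for all $z\in\OO_E$, with equality for units.

Stickelberger's theorem \cite[Proposition 6.13]{Wa} says that the Gauss sum of $\omega^{-(p^m-1)t}$ over $\mathbb F_{p^m}$ has valuation $\sum_{j=0}^{m-1}\{p^jt\}$, where $\{\cdot\}$ is the fractional part. Put $\alpha=i/(p-1)$ in the split case and $\alpha=i/(p+1)$ in the unramified case, so that $0<\alpha\leq\frac12$. Write $\mu=\omega^{(p-1)t}$ with $t\in[0,1)\cap\eps\Z$. In both cases
\[
v\bigl(\mathcal G(\mu^{-1})\mathcal G_1(\mu)\bigr)=t+\{\alpha-t\}+\{-\alpha-t\}.
\]
This equals $1-t$ if $t\leq\alpha$, and is at least $1+\alpha$ if $t>\alpha$. So the minimum is attained only at the largest $t\leq\alpha$, which is $t=\st(f)$. The lemma follows.
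\end{proof}

\begin{question}
For $d=1$ and $F=\Q$, the term $\eps$ in Theorem \ref{thm:siegel} cannot be lowered. What is the best constant for Siegel modular forms of degree $d\geq2$?
\end{question}

\begin{question}
In case (2) of Theorem \ref{thm:newform} we have determined the denominator, but not the valuation, which can be positive. What is its value? What replaces Theorem \ref{thm:newform} for newforms with non-trivial Nebentypus?
\end{question}

\end{document}
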